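\documentclass[11pt,letterpaper,leqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}

\title[Uniformly bounded eigenbases in higher rank]{Uniformly bounded eigenbases on compact Lie groups and symmetric spaces of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G$ be a compact connected Lie group. For an irreducible unitary representation $\pi$ of $G$, let $\cH_\pi$ be its space of matrix coefficients. We construct orthonormal bases $\{f_{\pi,j}\}$ of these spaces with
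\[
\sup_\pi\max_j\|f_{\pi,j}\|_{L^\infty(G)}<\infty .
\]
We also construct a uniformly bounded real orthonormal basis of Laplace eigenfunctions on every simply connected irreducible compact symmetric space of rank at least three in which Killing fields trivialize the normal bundle of a maximal flat. This includes the Grassmannians of $p$-planes in $\mathbb C^{p+q}$ and $\mathbb H^{p+q}$ for $3\le p<q$.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a compact connected Riemannian manifold, and normalize its measure to have mass one. We say that $M$ has a \emph{uniformly bounded eigenbasis} if $L^2(M;\mathbb R)$ has an orthonormal basis $\{f_j\}$ of Laplace eigenfunctions with $\sup_j\|f_j\|_\infty<\infty$. For an irreducible unitary representation $\pi$ of a compact connected Lie group $G$, let $D_\pi$ be its dimension and $\cH_\pi$ the span of its matrix coefficients. Then
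\[
L^2(G)=\bigoplus_\pi\cH_\pi,\qquad \dim\cH_\pi=D_\pi^2,
\]
and $\cH_\pi$ consists of eigenfunctions for every bi-invariant metric. On a torus, $\cH_\pi$ is spanned by a function of modulus one. In general the usual orthonormal basis $\{\sqrt{D_\pi}\,\pi_{ij}\}$ contains functions with supremum norm $\sqrt{D_\pi}$.

Toth and Zelditch~\cite{TZ} studied which manifolds other than flat ones can have uniformly bounded eigenfunctions, and asked whether $S^2$ has a uniformly bounded eigenbasis; see also \cite[Section~6.1]{JNT}. Large multiplicities do not settle such questions. On spheres, a random basis only gives a bound of order $\sqrt{\log n}$ in degree $n$~\cite{BL}.

The first constructions were holomorphic. Ryll and Wojtaszczyk~\cite{RW} found one bounded normalized homogeneous polynomial of each degree on the complex sphere. Shiffman~\cite{Sh} and Marzo and Ortega-Cerd\`a~\cite{MO} obtained bounded orthonormal systems of positive density by applying a Fourier matrix to localized functions. Complete bases of homogeneous polynomials are due to Bourgain~\cite{B1,B2} in two and three variables, and to \cite{GFR,WZZ} in general.

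Recently He, Wang, Zhang and Zhu~\cite{HWZZ} proved that $S^d$ has a uniformly bounded eigenbasis for every $d\ge3$. Dai and Ran~\cite{DR} proved this independently for odd $d$. To our knowledge, all nonflat examples in the literature are obtained from these spheres by forming products and quotients.

Our first theorem treats all compact connected Lie groups. Its case $G=SU(2)$ is the case $d=3$ of \cite{HWZZ,DR}.

\begin{theorem}\label{thm:group}
For every compact connected Lie group $G$ there is a constant $C_G$ with the following property. For every irreducible unitary representation $\pi$ of $G$, the space $\cH_\pi$ has an orthonormal basis $\{f_{\pi,j}\}$ with
\[
\max_{1\le j\le D_\pi^2}\|f_{\pi,j}\|_{L^\infty(G)}\le C_G .
\]
If $\pi$ is self-dual, the basis can be taken real. In particular, $G$ has a uniformly bounded eigenbasis, the same one for all bi-invariant metrics.
\end{theorem}

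A group is filled by the cosets of a maximal torus. For symmetric spaces we need only a local form of this property. We call a compact symmetric space \emph{framed} if there are Killing fields whose normal components along a maximal flat form a basis of the normal space at every point of that flat. A neighborhood of the flat is then filled by disjoint flats.

\begin{theorem}\label{thm:sym}
Let $M$ be a simply connected irreducible compact symmetric space of rank at least three. If $M$ is framed, then $M$ has a uniformly bounded eigenbasis.
\end{theorem}

\begin{corollary}\label{cor:list}
Each of the following spaces has a uniformly bounded eigenbasis.
\begin{enumerate}
\item[(i)] The Grassmannians of $p$-planes in $\mathbb C^{p+q}$ and in $\mathbb H^{p+q}$, where $3\le p\le q$, and $p$ is even if $p=q$.
\item[(ii)] The Grassmannians of oriented $p$-planes in $\mathbb R^{p+q}$, where $p\ge3$, $q\ge2p-1$ and $p+q$ is even.
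\item[(iii)] $SU(2p)/Sp(p)$ for $p\ge4$, and $SO(2p)/U(p)$ for $p\ge7$, $p\not\equiv2\pmod4$.
\item[(iv)] $E_6/SU(6)SU(2)$, $E_7/Spin(12)SU(2)$ and $E_8/E_7SU(2)$.
\end{enumerate}
\end{corollary}

The sphere $S^2$ is not framed, and the question for $S^2$ is not answered here. For framed spaces of rank two other than groups, we obtain bounded bases only for highest weights in a closed subcone of the open Weyl chamber; see Proposition~\ref{prop:energy}.

We follow the scheme of~\cite{HWZZ}: transplant a Wilson basis to small cubes of phase space, mix functions whose supports barely overlap, complete the system at random, and equalize the norms with a Haar matrix. The subspace $W$ of Section~6 generalizes the families of great circles used on odd spheres in~\cite{DR}. The new difficulty in higher rank is that phase space degenerates as the highest weight approaches a wall of the Weyl chamber. For groups we overcome it with operator-valued wave packets and an induction over Levi subgroups. For symmetric spaces we prove an estimate which is weaker near the walls but holds for all weights. We then average it over a whole Laplace eigenspace, using the distribution of lattice points on spheres.

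Here is the plan. Section~2 compares coherent states on a flag manifold with those of the Fock space. Sections~3 and~4 turn them into an almost complete orthonormal system, and Section~5 proves Theorem~\ref{thm:group}. Section~6 describes Gaussian beams along maximal flats. Section~7 contains the estimate for all weights, and Section~8 proves Theorem~\ref{thm:sym} and Corollary~\ref{cor:list}.

\section{Flag manifolds and coherent states}

In Sections~2--4, $G$ is compact and simply connected. Fix a maximal torus, a set of positive roots and an invariant inner product on $\mathfrak g$. For a dominant weight $\omega$, let $(\pi_\omega,V_\omega)$ be the irreducible representation with unit highest weight vector $v_\omega$. Hermitian products are linear in the first variable.

Fix linearly independent dominant weights $\omega_1,\dots,\omega_r$ and a number $\eta>0$. Put $\varepsilon=(1000\dim G)^{-1}$. We consider highest weights $\lambda=\nu+\mu$, where $\mu$ is dominant and
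\begin{equation}\label{eq:standing}
\begin{gathered}
\nu=\sum_in_i\omega_i,\qquad n_i\in\mathbb N,\qquad n=\max_in_i,\qquad t=\min_in_i\ge n^\eta,\\
|\mu|\le B,\qquad B=\lceil t^\varepsilon\rceil .
\end{gathered}
\end{equation}
If $V_\lambda$ is self-dual, we also require that duality permutes the $\omega_i$ and preserves the coefficients $n_i$. We always take $n$ sufficiently large. Positive constants $c,C$ are independent of $\lambda$, and $O(n^{-\infty})$ means $O(n^{-k})$ for every $k$.

Write $v_i=v_{\omega_i}$, and let $L$ be the common stabilizer of the lines $\mathbb Cv_i$. It is the centralizer of $\nu$, so it is connected. Set
\[
X=G/L,\qquad o=L\in X,\qquad \fn=\mathfrak l^\perp,\qquad \dim\fn=2m .
\]
For each of the $m$ positive roots $\beta$ with $(\nu,\beta)>0$, choose a root vector $F_\beta$ of weight $-\beta$ such that $\|F_\beta v_\omega\|^2=(\omega,\beta)$ for all dominant $\omega$. We identify $z\in\mathbb C^m$ with $\sum_\beta(z_\beta F_\beta-\bar z_\beta F_\beta^*)\in\fn$. Define
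\[
(\Xi z)_\beta=(\nu,\beta)^{-1/2}z_\beta,\qquad \chi_g(z)=ge^{\Xi z}o\quad(g\in G).
\]
Then $\|\Xi\|\le Ct^{-1/2}$ and $\|\Xi^{-1}\|\le Cn^{1/2}$.

Let $d_X$ be a fixed invariant Riemannian distance on $X$. The Fubini--Study distances give a second invariant metric,
\[
\delta(go,ho)^2=\sum_in_i\arccos^2|\langle gv_i,hv_i\rangle| .
\]
Since $X$ is embedded in the product of the projective spaces of the $V_{\omega_i}$,
\begin{equation}\label{eq:metrics}
c\sqrt t\,d_X\le\delta\le C\sqrt n\,d_X .
\end{equation}

Write $(\pi,V)=(\pi_\lambda,V_\lambda)$ and $D=\dim V$. Let $E\subset V$ be the irreducible $L$-module generated by $v_\lambda$, and put $d_0=\dim E$. Our coherent states are the isometries
\[
\Phi_g=\pi(g)|_E\colon E\to V .
\]
The projection $\Pi_p=\Phi_g\Phi_g^*$ depends only on $p=go$. Let $\vol$ be the invariant measure on $X$ of total mass $D/d_0$.

Let $\mathcal F$ be the Fock space over $\mathbb C^m$, with normalized reproducing kernels $\psi_z$. For a suitable multiple $dz$ of Lebesgue measure,
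\[
\langle\psi_z,\psi_w\rangle=e^{z\cdot\bar w-|z|^2/2-|w|^2/2},\qquad
u=\int\langle u,\psi_z\rangle\psi_z\,dz\quad(u\in\mathcal F).
\]

\begin{lemma}\label{lem:coherent}
We have $d_0\le CB^{\dim G}$, and the following hold.
\begin{enumerate}
\item[(i)] $\int_X\Pi_p\,d\vol(p)=I$ and $\|\Phi_h^*\Phi_g\|\le e^{-\delta(go,ho)^2/2}$.
\item[(ii)] For some $c_0>0$, the map $\chi_g$ is injective on $\{|\Xi z|\le c_0\}$. On this set $\delta(\chi_g(z),go)\asymp|z|$ and $d\vol\asymp dz$. Its image contains the $\delta$-ball of radius $c\sqrt t$ about $go$.
\item[(iii)] For $|z|,|w|\le B^4$,
\[
\delta(\chi_g(z),\chi_g(w))=|z-w|+O(1),\qquad
\Phi_{ge^{\Xi w}}^*\Phi_{ge^{\Xi z}}=\langle\psi_z,\psi_w\rangle I+O(t^{-2/5}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Realize $V$ as the highest component of $\bigotimes_iV_{\omega_i}^{\otimes n_i}\otimes V_\mu$. Then $E=\bigotimes_iv_i^{\otimes n_i}\otimes E_\mu$, where $E_\mu$ is the $L$-module generated by $v_\mu$. Hence $d_0\le\dim V_\mu\le CB^{\dim G}$. If $P_\mu$ is the projection onto $E_\mu$, then
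\begin{equation}\label{eq:product}
\Phi_h^*\Phi_g=\prod_i\langle gv_i,hv_i\rangle^{n_i}\cdot P_\mu\pi_\mu(h^{-1}g)|_{E_\mu}.
\end{equation}
Since $\cos s\le e^{-s^2/2}$ on $[0,\pi/2]$, the scalar factor has modulus at most $e^{-\delta(go,ho)^2/2}$. This gives the inequality in (i). The identity follows from Schur's lemma by taking traces.

Let $Z\in\fn$ be small and write $e^Zv_i=v_i+y$. The operator $Z$ is skew-adjoint and $\langle Zv_i,v_i\rangle=0$. The exponential series therefore gives
\[
y=Zv_i+O(|Z|\,\|Zv_i\|),\qquad
\langle y,v_i\rangle=-\tfrac12\|Zv_i\|^2+O(|Z|\,\|Zv_i\|^2).
\]
Hence, for small $Z,Z'\in\fn$,
\begin{align*}
\log\langle e^Zv_i,e^{Z'}v_i\rangle
&=\langle Zv_i,Z'v_i\rangle-\tfrac12\|Zv_i\|^2-\tfrac12\|Z'v_i\|^2\\
&\quad+O\bigl((|Z|+|Z'|)(\|Zv_i\|^2+\|Z'v_i\|^2)\bigr).
\end{align*}
Take $Z=\Xi z$ and $Z'=\Xi w$. The vectors $F_\beta v_i$ are orthogonal for distinct $\beta$, so $\sum_in_i\langle Zv_i,Z'v_i\rangle=z\cdot\bar w$. Put $\Delta=(|Z|+|Z'|)(|z|^2+|w|^2)$. Multiplying by $n_i$ and summing, and using $\arccos^2u=-2\log u+O((1-u)^2)$, we obtain
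\begin{equation}\label{eq:gauss}
\begin{gathered}
\prod_i\langle e^Zv_i,e^{Z'}v_i\rangle^{n_i}=\langle\psi_z,\psi_w\rangle e^{O(\Delta)},\\
\delta(\chi_g(z),\chi_g(w))^2=|z-w|^2+O(\Delta).
\end{gathered}
\end{equation}
The case $w=0$ gives the distance estimate in (ii). Weyl's dimension formula for $G$ and for $L$ gives $D/d_0\asymp\prod_\beta(\nu,\beta)=(\det_{\mathbb R}\Xi)^{-1}$, and so $d\vol\asymp dz$. The last claim in (ii) follows from \eqref{eq:metrics}.

In (iii) we have $\Delta\le Ct^{-1/2}B^{12}\le t^{-2/5}$. Moreover,
\begin{equation}\label{eq:mu}
\|\pi_\mu(e^Z)-I\|\le C|\mu|\,|Z| .
\end{equation}
Thus (iii) follows from \eqref{eq:product} and \eqref{eq:gauss}.
\end{proof}

Suppose that $V$ is self-dual. Then there is an antiunitary operator $J$ on $V$ which commutes with $G$ and satisfies $J^2=\pm I$. Let $w_0\in G$ represent the longest element of the Weyl group. Since $w_0\nu=-\nu$, it normalizes $L$. Both $Jv_\lambda$ and $\pi(w_0)v_\lambda$ are lowest weight vectors, so $JE=\pi(w_0)E$. With $J_0=\pi(w_0)^{-1}J|_E$ we have
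\begin{equation}\label{eq:J}
J\Phi_gJ_0^{-1}=\Phi_{gw_0}.
\end{equation}
The involution $\iota(go)=gw_0o$ of $X$ commutes with $G$ and preserves $\vol$. It preserves $\delta$ by our assumption on duality. Also $\delta(p,\iota p)\ge\sqrt t$, because $w_0v_i\perp v_i$.

When $V$ is not self-dual, all terms involving $J$ or $\iota$ below are to be omitted.

\section{Wilson systems on small cubes}

We call real linear coordinates $x_1,\dots,x_{2m}$ on $\fn$ \emph{canonical} if
\[
\operatorname{Im}(z\cdot\bar w)=\pi\sum_{k=1}^m\bigl(x_{m+k}(z)x_k(w)-x_k(z)x_{m+k}(w)\bigr).
\]
Fix such coordinates, independently of $\lambda$, and use them to identify $\fn$ with $\mathbb R^{2m}$. The letter $\sigma$ ranges over the $2^{2m}$ changes of sign of the coordinates.

\begin{lemma}\label{lem:wilson}
There is a set $\mathcal I\subset(\frac12\mathbb Z)^{2m}$ such that, for every $z_0\in\fn$, the space $\mathcal F$ has an orthonormal basis $\{u_a\}_{a\in\mathcal I}$ with
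\[
|\langle u_a,\psi_z\rangle|\le C_k\sum_\sigma(1+|z-z_0-\sigma a|)^{-k}\qquad\text{for every }k.
\]
\end{lemma}

\begin{proof}
Daubechies, Jaffard and Journ\'e~\cite{DJJ} constructed a Schwartz function $\vartheta$ for which the following functions form an orthonormal basis of $L^2(\mathbb R)$. They are $\vartheta(y-j)$ for $j\in\mathbb Z$, together with $\sqrt2\,\vartheta(y-\frac j2)\cos2\pi ly$ for $j+l$ even and $\sqrt2\,\vartheta(y-\frac j2)\sin2\pi ly$ for $j+l$ odd, where $l\ge1$. Index them by $(j,0)$ and $(\frac j2,l)$, and form tensor products. The product with index $a$ is a combination, with bounded coefficients, of the time-frequency shifts of $\vartheta^{\otimes m}$ by the points $\sigma a$.

By the Stone--von Neumann theorem~\cite[Chapter~1]{Fo}, we may identify $\mathcal F$ with $L^2(\mathbb R^m)$ so that the Weyl operator of $z$ is, up to a phase, the time-frequency shift by $(x_k(z))_k$. The vector $\psi_0$ then becomes a Gaussian, and $\psi_z$ is its image under this operator. The inner product of two shifted Schwartz functions decays rapidly in the difference of the shifts. This proves the case $z_0=0$. In general, apply the Weyl operator of $z_0$.
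\end{proof}

A \emph{small cube} is a closed cube $Q\subset[-B^3,B^3]^{2m}$ of the grid $B^2\mathbb Z^{2m}$. Let $z_Q$ be its center. Let $Q^k$ be the cube obtained by moving each face of $Q$ inward by $kB$. Set
\[
\mathcal I_Q=\{a\in\mathcal I:z_Q+a\in Q^2\},\qquad
\kappa_a(z)=\sum_\sigma(1+|z-z_Q-\sigma a|)^{-10m}.
\]
Then
\begin{equation}\label{eq:kappa}
\#\mathcal I_Q\le CB^{4m},\qquad \int\kappa_a\,dz\le C,\qquad \sum_a\kappa_a\le C .
\end{equation}

\begin{lemma}\label{lem:local}
Let $g\in G$, let $Q$ be a small cube, and write $\Phi(z)=\Phi_{ge^{\Xi z}}$. There are isometries $U_a\colon E\to V$, $a\in\mathcal I_Q$, with orthogonal ranges, of the form
\begin{equation}\label{eq:U}
U_a=\int_{Q^1}\Phi(z)\bigl(\phi_a(z)I+R_a(z)\bigr)\,dz,\qquad
|\phi_a|+d_0\|R_a\|\le C\kappa_a .
\end{equation}
Here $\phi_a(z)\in\mathbb C$ and $R_a(z)\in\operatorname{End}E$. The projection $P_Q$ onto the sum of the ranges satisfies
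\begin{equation}\label{eq:localcomplete}
\|(I-P_Q)\Phi(z)\|^2\le Ct^{-1/3},\qquad z\in Q^3 .
\end{equation}
\end{lemma}

\begin{proof}
Take the basis of Lemma~\ref{lem:wilson} with $z_0=z_Q$. For $a\in\mathcal I_Q$, put
\[
\phi_a(z)=\langle u_a,\psi_z\rangle,\qquad T_a=\int_{Q^1}\phi_a(z)\Phi(z)\,dz .
\]
All the points $z_Q+\sigma a$ lie in $Q^2$. Hence $\int_{Q^1}\phi_a(z)\psi_z\,dz=u_a+O(n^{-\infty})$. Since $\int|\phi_a|\le C$, Lemma~\ref{lem:coherent}(iii) gives, for $z\in Q$,
\begin{equation}\label{eq:gram}
T_b^*T_a=\delta_{ab}I+O(t^{-2/5}),\qquad
T_a^*\Phi(z)=\overline{\phi_a(z)}\,I+O(t^{-2/5}).
\end{equation}
Let $T=(T_a)\colon E^{\mathcal I_Q}\to V$. Then $\|T^*T-I\|\le CB^{4m}t^{-2/5}\le t^{-1/3}$. Define the $U_a$ to be the components of the isometry $T(T^*T)^{-1/2}$. They have the form \eqref{eq:U} with
\[
R_a(z)=\sum_b\phi_b(z)\bigl((T^*T)^{-1/2}-I\bigr)_{ba}=O(t^{-1/3}).
\]
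On $Q$ we have $\kappa_a\ge cB^{-20m}\ge d_0t^{-1/3}$, by the choice of $\varepsilon$. This proves \eqref{eq:U}.

Let $z\in Q^3$. If $a\in\mathcal I\setminus\mathcal I_Q$, then all the points $z_Q+\sigma a$ lie outside $Q^2$. Thus Parseval's identity gives $\sum_{a\in\mathcal I_Q}|\phi_a(z)|^2=1-O(n^{-\infty})$. By \eqref{eq:kappa} and \eqref{eq:gram}, $\|T^*\Phi(z)v\|^2\ge1-Ct^{-2/5}$ for every unit vector $v\in E$. Since $P_Q=T(T^*T)^{-1}T^*$, we obtain \eqref{eq:localcomplete}.
\end{proof}

\section{An almost complete orthonormal system}

Choose a maximal $c_1B^3$-separated set $g_1o,g_2o,\dots$ in $(X,\delta)$. Write $\chi_j=\chi_{g_j}$ and $\Omega_j=\chi_j([-B^3,B^3]^{2m})$. If $c_1$ is a small constant, the $\Omega_j$ cover $X$ by Lemma~\ref{lem:coherent}(ii).

For a small cube $Q$, we \emph{keep} the pair $(j,Q)$ if $\chi_j(Q)$ meets no $\Omega_i$ and no $\iota\Omega_i$ with $i<j$. Let $\mathcal B$ be the complement in $X$ of the union of the sets $\chi_j(Q^3)$ and $\iota\chi_j(Q^3)$ over all kept pairs.

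\begin{lemma}\label{lem:tiling}
The kept pairs have the following properties.
\begin{enumerate}
\item[(i)] The sets $\chi_j(Q^1)$ and $\iota\chi_j(Q^1)$ are at mutual $\delta$-distance at least $cB$. The centers $\chi_j(z_Q)$ are at mutual $\delta$-distance at least $cB^2$.
\item[(ii)] There is a set $S_0\subset\mathbb R$ of measure at most $CB^2$ such that
\[
\mathcal B\subset\bigcup_j\bigl(\chi_j(S)\cup\iota\chi_j(S)\bigr),
\]
where $S$ consists of the points of $[-2B^3,2B^3]^{2m}$ with at least one coordinate in $S_0$.
\item[(iii)] $\vol(\mathcal B)\le C\vol(X)/B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $\Omega_j\cap\iota\Omega_j=\varnothing$, since $\delta(p,\iota p)\ge\sqrt t$. Hence the sets $\chi_j(\operatorname{int}Q)$ and their images under $\iota$ are pairwise disjoint. By Lemma~\ref{lem:coherent}(ii) and (iii), $\chi_j(\operatorname{int}Q)$ contains the $cB$-neighborhood of $\chi_j(Q^1)$ and the ball of radius $cB^2$ about $\chi_j(z_Q)$.

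(ii) Let $p\in\mathcal B$, and let $j$ be the least index with $p\in\Omega_j\cup\iota\Omega_j$. Replacing $p$ by $\iota p$ if necessary, write $p=\chi_j(z)$ with $z$ in a small cube $Q$. If $(j,Q)$ is kept, then $z\notin Q^3$, so a coordinate of $z$ is within $3B$ of $B^2\mathbb Z$. Otherwise $p$ or $\iota p$ is within $CB^2$ of some $\Omega_i$ with $i<j$, but does not belong to it. That point is $\chi_i(w)$, where $B^3<\max_k|x_k(w)|\le B^3+CB^2$. Both cases are covered by a set $S_0$ of the stated measure.

(iii) The set $S$ has measure at most $CB^{6m-1}$. By separation and Lemma~\ref{lem:coherent}(ii), there are at most $CB^{-6m}\vol(X)$ indices $j$.
\end{proof}

Let $\mathcal A$ be the set of triples $\ba=(j,Q,a)$ with $(j,Q)$ kept and $a\in\mathcal I_Q$. Let $U_\ba$ be the isometry given by Lemma~\ref{lem:local} with $g=g_j$.

\begin{proposition}\label{prop:global}
There are isometries $\widetilde U_\ba=U_\ba+O(n^{-\infty})$, $\ba\in\mathcal A$, such that the ranges of all the $\widetilde U_\ba$ and $J\widetilde U_\ba$ are mutually orthogonal. The projection $P$ onto the orthogonal complement of these ranges satisfies
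\begin{equation}\label{eq:remainder}
\|Pu\|^2\le2\int_{\mathcal B}\|\Pi_pu\|^2\,d\vol(p)+B^{-1}\|u\|^2,\qquad u\in V .
\end{equation}
In particular, $\tr P\le CD/B$.
\end{proposition}

\begin{proof}
Say that a vector is \emph{carried by} $X'\subset X$ if it is an integral of vectors in the ranges of the $\Pi_p$, $p\in X'$, whose norms have integral at most $n^C$. By Lemma~\ref{lem:coherent}(i), vectors carried by two different sets of Lemma~\ref{lem:tiling}(i) have inner product $O(n^{-\infty})$. Also $D$ and $\#\mathcal A$ are at most $n^C$.

It follows from \eqref{eq:J} and \eqref{eq:U} that the operator $\mathcal U$ with components $U_\ba$ and $JU_\ba J_0^{-1}$ satisfies $\mathcal U^*\mathcal U=I+O(n^{-\infty})$. The operator
\[
\Theta=\mathcal U\mathcal U^*=\sum_\ba\bigl(U_\ba U_\ba^*+JU_\ba U_\ba^*J^{-1}\bigr)
\]
commutes with $J$. Put $\widetilde U_\ba=\Theta^{-1/2}U_\ba$, the inverse being taken on the range of $\Theta$. Since $\Theta^{-1/2}\mathcal U=\mathcal U(\mathcal U^*\mathcal U)^{-1/2}$ is an isometry, the first assertion follows.

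Let $\|u\|=1$. Enumerate the sets $\chi_j(Q^3)$ and $\iota\chi_j(Q^3)$ as $X_1,X_2,\dots$, and let $P_k$ be the corresponding projection $P_Q$ or $JP_QJ^{-1}$. Put $X_0=\mathcal B$. By Lemma~\ref{lem:coherent}(i),
\[
u=\sum_{k\ge0}y_k,\qquad y_k=\int_{X_k}\Pi_pu\,d\vol(p).
\]
The operator $\int_{\mathcal B}\Pi_p\,d\vol$ lies between $0$ and $I$, so $\|y_0\|^2\le\int_{\mathcal B}\|\Pi_pu\|^2\,d\vol$. For $k\ge1$, put $y_k'=(I-P_k)y_k$. By \eqref{eq:localcomplete} and the Cauchy--Schwarz inequality,
\[
\|y_k'\|^2\le Ct^{-1/3}B^{4m}\int_{X_k}\|\Pi_pu\|^2\,d\vol(p).
\]
The vectors $y_k'$ are carried by different sets of Lemma~\ref{lem:tiling}(i). Hence
\[
\Bigl\|\sum_{k\ge1}y_k'\Bigr\|^2\le Ct^{-1/3}B^{4m}=o(B^{-1}).
\]
Finally, $PP_k=O(n^{-\infty})$, so $Pu=Py_0+P\sum_{k\ge1}y_k'+O(n^{-\infty})$. This proves \eqref{eq:remainder}. Summing over an orthonormal basis gives $\tr P\le2d_0\vol(\mathcal B)+D/B\le CD/B$.
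\end{proof}

\section{Proof of Theorem~\ref{thm:group}}

Let $\cH$ be a finite-dimensional space of continuous functions on a compact homogeneous space. Set
\[
\mathcal K_\cH(x)=\sum_j|f_j(x)|^2,\qquad \cE(\cH)=\min\sum_j\|f_j\|_\infty^2 .
\]
Here $\{f_j\}$ is an orthonormal basis of $\cH$. The minimum is over all such bases, which we require to be real when $\cH=\overline\cH$.

The next lemma is Olevskii's argument~\cite{Ol}, in the form of \cite[Lemma~7.2]{HWZZ}; see also~\cite{GFR}. The random completion in the lemma after it is that of \cite[Lemma~7.1]{HWZZ}.

\begin{lemma}\label{lem:haar}
If $\cE(\cH)\le A^2\dim\cH$, then $\cH$ has an orthonormal basis bounded by $(1+2\sqrt2)A$. The basis is real if $\cH=\overline\cH$.
\end{lemma}

\begin{proof}
Take a minimizing basis. For each member $f$ with $\|f\|_\infty>A$, choose $k\ge0$ with $2^k\le\|f\|_\infty^2/A^2<2^{k+1}$. The sum of these numbers $2^k$ is at most $\dim\cH$. We may therefore give each such $f$ its own group of $2^k-1$ members bounded by $A$. Apply the orthogonal Haar matrix of order $2^k$ to $f$ and its group, with $f$ assigned to the constant column. Each resulting function is bounded by $2^{-k/2}\|f\|_\infty+A\sum_{i\ge1}2^{-i/2}\le(1+2\sqrt2)A$.
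\end{proof}

\begin{lemma}\label{lem:complete}
Let $\cH$ be the isotypic component of highest weight $\lambda$ in $L^2(G/K)$, where $K$ is a closed subgroup. Let $\mathcal S\subset\cH$ be an orthonormal system, divided into $N$ classes, with $\sum|f|\le A$ everywhere for the sum over each class. If $\cH=\overline\cH$, assume that $\mathcal S\perp\overline{\mathcal S}$ and let $\mathcal R$ be the orthogonal complement of $\mathcal S\cup\overline{\mathcal S}$ in $\cH$. Otherwise let $\mathcal R$ be that of $\mathcal S$. Then
\[
\cE(\cH)\le4NA^2+C\log(2+|\lambda|)\sup\mathcal K_{\mathcal R}.
\]
\end{lemma}

\begin{proof}
Apply the unitary Fourier matrix to each class. A class of size $k$ gives $k$ functions bounded by $Ak^{-1/2}$. If $\cH=\overline\cH$, replace each new function $f$ and its conjugate by $\sqrt2\operatorname{Re}f$ and $\sqrt2\operatorname{Im}f$. The squared supremum norms add up to at most $4NA^2$.

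Along a one-parameter subgroup of unit speed, a function $f\in\cH$ is an exponential sum with frequencies $O(|\lambda|)$. Bernstein's inequality gives $\|\nabla f\|_\infty\le C|\lambda|\,\|f\|_\infty$. Thus $\|f\|_\infty$ is at most twice the maximum of $|f|$ over a fixed set of at most $(2+|\lambda|)^C$ points. For a standard Gaussian vector $F$ in $\mathcal R$, taken real if $\cH=\overline\cH$, the union bound gives
\[
\mathbb E\|F\|_\infty^2\le C\log(2+|\lambda|)\sup\mathcal K_{\mathcal R}.
\]
The variables $\|F\|_2$ and $F/\|F\|_2$ are independent, and $\mathbb E\|F\|_2^2=\dim\mathcal R$. So the left side equals the expectation of $\sum_j\|f_j\|_\infty^2$ for a Haar-distributed orthonormal basis of $\mathcal R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:group}]
We use induction on $\dim G$. The group $G$ is finitely covered by the product of a torus and a simply connected group. The torus only multiplies $\cH_\pi$ by a character, which is trivial if $\pi$ is self-dual. We may thus assume that $G$ is simply connected, of rank $\ell\ge1$. We may also disregard finitely many representations.

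Expand the highest weight $\lambda$ of $\pi$ in the fundamental weights, and let $n$ be the largest coefficient. Put $\gamma=\varepsilon/2$. One of the $\ell$ intervals
\[
\bigl(n^{\gamma^{k+1}},n^{\gamma^k}\bigr),\qquad0\le k<\ell,
\]
contains no coefficient. Let $\omega_1,\dots,\omega_r$ be the fundamental weights with coefficient at least $n^{\gamma^k}$, and let $\mu$ be the sum of the remaining terms. Then $|\mu|\le Ct^\gamma$, so \eqref{eq:standing} holds with $\eta=\gamma^\ell$. The condition on duality holds as well. There are finitely many possibilities for $\{\omega_i\}$, and we fix one.

Let $\tau$ be the representation of $L$ on $E$. The group $L$ is connected and $\dim L<\dim G$. By the induction hypothesis, there is a Hilbert--Schmidt orthonormal basis $\{A_k\}$ of $\operatorname{End}E$ with
\begin{equation}\label{eq:induction}
\sqrt{d_0}\,|\tr(A_k\tau(l))|\le C,\qquad l\in L .
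\end{equation}
We also have the trivial bound
\begin{equation}\label{eq:trivial}
\sqrt{d_0}\,|\tr(A_kR)|\le d_0\|R\|,\qquad R\in\operatorname{End}E .
\end{equation}
We claim that
\begin{equation}\label{eq:key}
\sqrt{d_0}\,|\tr(A_k\Phi_h^*\Phi_g)|\le Ce^{-\delta(go,ho)^2/4},\qquad g,h\in G .
\end{equation}
If $\delta(go,ho)\ge B$, this follows from \eqref{eq:trivial}, Lemma~\ref{lem:coherent}(i) and $d_0\le CB^{\dim G}$. Otherwise $h^{-1}g=e^{\Xi z}l$ with $|z|\le CB$ and $l\in L$. By \eqref{eq:product} and \eqref{eq:mu},
\[
\Phi_h^*\Phi_g=\zeta\bigl(\tau(l)+O(B^2t^{-1/2})\bigr),\qquad|\zeta|\le e^{-\delta(go,ho)^2/2}.
\]
Since $d_0B^2t^{-1/2}\le1$, the claim follows from \eqref{eq:induction} and \eqref{eq:trivial}.

For $\ba=(j,Q,a)$, let $\kappa_\ba$ be the function on $X$ equal to $\kappa_a\circ\chi_j^{-1}$ on $\chi_j(Q^1)$ and to zero elsewhere. If $\pi$ is self-dual, let $\mathcal A'$ consist of $\mathcal A$ and a second copy $\{\bar\ba\}$, with
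\[
\widetilde U_{\bar\ba}=J\widetilde U_\ba J_0^{-1},\qquad\kappa_{\bar\ba}=\kappa_\ba\circ\iota .
\]
By \eqref{eq:J}, $JU_\ba J_0^{-1}$ has the form \eqref{eq:U} with $g_je^{\Xi z}$ replaced by $g_je^{\Xi z}w_0$. If $\pi$ is not self-dual, put $\mathcal A'=\mathcal A$. Let $\mathcal S$ consist of the functions
\[
f_{\ba,\bb,k}(g)=\sqrt D\,\tr\bigl(A_k\widetilde U_\bb^*\pi(g)\widetilde U_\ba\bigr),\qquad
\ba\in\mathcal A,\quad\bb\in\mathcal A',\quad1\le k\le d_0^2 .
\]
They are orthonormal by Schur's relations. In the self-dual case, the identity $\overline{\langle\pi(g)u,v\rangle}=\langle\pi(g)Ju,Jv\rangle$ shows that $\overline{\mathcal S}$ has the same span as the functions $f_{\bar\ba,\bb,k}$. Hence $\mathcal S\perp\overline{\mathcal S}$.

Insert \eqref{eq:U} in the definition of $f_{\ba,\bb,k}$. Estimate the term with two scalar coefficients by \eqref{eq:key}, and the other three terms by \eqref{eq:trivial} and Lemma~\ref{lem:coherent}(i). We obtain
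\[
|f_{\ba,\bb,k}(g)|\le C\sqrt{\frac D{d_0}}\iint\kappa_\ba(p)\kappa_\bb(q)e^{-\delta(gp,q)^2/4}\,d\vol(p)\,d\vol(q)+O(n^{-\infty}).
\]
By \eqref{eq:kappa} and Lemma~\ref{lem:tiling}(i), $\sum_\bb\kappa_\bb\le C$ and $\int\kappa_\ba\,d\vol\le C$. By Lemma~\ref{lem:coherent}(ii), the exponential has bounded integral in $q$. Therefore
\[
\sum_{\bb\in\mathcal A'}|f_{\ba,\bb,k}(g)|\le C\sqrt{D/d_0}.
\]
Divide $\mathcal S$ into classes according to $(\ba,k)$. There are at most $(D/d_0)d_0^2=Dd_0$ classes. The space $\mathcal R$ of Lemma~\ref{lem:complete} satisfies
\[
\mathcal K_{\mathcal R}(g)=D\,\|\pi(g)-(I-P)\pi(g)(I-P)\|_{\mathrm{HS}}^2\le2D\tr P\le CD^2/B .
\]
Consequently
\[
\cE(\cH_\pi)\le CD^2+CD^2B^{-1}\log n\le CD^2,
\]
and Lemma~\ref{lem:haar} gives the required basis.

To obtain a real eigenbasis of $L^2(G)$, take one representation from each pair $\pi\not\cong\bar\pi$ and use the functions $\sqrt2\operatorname{Re}f_{\pi,j}$ and $\sqrt2\operatorname{Im}f_{\pi,j}$.
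\end{proof}

\section{Maximal flats and Gaussian beams}

From now on $M=G/K$ is a simply connected irreducible compact symmetric space of rank $r\ge2$. Here $G$ is simply connected and $K$ is the fixed group of an involution $\theta$. We use the structure theory in \cite{He1} and \cite[Chapter~V, Section~4]{He2}.

Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$, and let $\mathfrak a\subset\mathfrak p$ be maximal abelian. Choose a maximal torus containing $\exp\mathfrak a$, with compatible orders. Let $\Sigma^+$ be the set of positive restricted roots, $m_\alpha$ their multiplicities, and $\rho=\frac12\sum m_\alpha\alpha$. Set
\[
\Gamma=\{\lambda\in\mathfrak a^*:(\lambda,\alpha)/(\alpha,\alpha)\in\mathbb Z\text{ for all }\alpha\in\Sigma^+\}.
\]
The dominant elements of $\Gamma$ form a semigroup $\Gamma^+$ with free generators $\omega_1,\dots,\omega_r$. Each $\omega_i$ is orthogonal to all simple restricted roots but one. By the Cartan--Helgason theorem,
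\[
L^2(M)=\bigoplus_{\lambda\in\Gamma^+}\cH_\lambda,\qquad\cH_\lambda\cong V_\lambda,
\]
and the Laplace eigenvalue on $\cH_\lambda$ is $|\lambda+\rho|^2-|\rho|^2$. If $v_K\in V_\lambda$ is a unit $K$-fixed vector, a unitary isomorphism $u\mapsto f_u$ is given by
\[
f_u(gK)=\sqrt D\,\langle u,\pi(g)v_K\rangle .
\]
When $V_\lambda$ is self-dual, we take $J$ to correspond to complex conjugation. By Weyl's formula,
\begin{equation}\label{eq:dimension}
D=\dim\cH_\lambda\asymp\prod_{\alpha\in\Sigma^+}\bigl(1+(\lambda,\alpha)\bigr)^{m_\alpha}.
\end{equation}

We use Sections~2--4 with these $\omega_i$ and with $\mu=0$, so that $E=\mathbb Cv_\lambda$. Duality preserves $\Gamma^+$ and hence permutes the $\omega_i$. The group $L$ is the centralizer of $\mathfrak a$, we have $L=(K\cap L)\exp\mathfrak a$, and $m=\sum m_\alpha=\dim M-r$. Since the root system is irreducible and $r\ge2$, we have $m>r$.

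There is a real linear identification of $\fn$ with $\bigoplus_\alpha\mathbb C^{m_\alpha}$ in which $\fn\cap\mathfrak k$ is the real part and $\fn\cap\mathfrak p$ is the imaginary part. On $\mathbb C^{m_\alpha}$, the maps $\Xi$ and $\Ad(e^H)$, $H\in\mathfrak a$, are multiplication by $(\lambda,\alpha)^{-1/2}$ and $e^{i\alpha(H)}$. Set
\[
\Lambda_H=\Ad(e^H)(\fn\cap\mathfrak k)=\bigoplus_\alpha e^{i\alpha(H)}\mathbb R^{m_\alpha}.
\]
These subspaces form a compact family, and $\Xi$ preserves each of them.

\begin{lemma}\label{lem:framed}
The space $M$ is framed if and only if there is a real subspace $W\subset\fn$ with
\begin{equation}\label{eq:W}
\dim W=m,\qquad W\cap\Lambda_H=\{0\}\quad\text{for all }H\in\mathfrak a .
\end{equation}
In this case the following hold.
\begin{enumerate}
\item[(i)] $\rho$ lies in the lattice generated by $\Sigma^+$. In particular, $2\rho\in\Gamma$.
\item[(ii)] One can choose $W$ and canonical coordinates so that $W$ is spanned by coordinate axes and no coordinate function vanishes identically on any $\Lambda_H$.
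\end{enumerate}
\end{lemma}

\begin{proof}
Translate the Killing field of $Z\in\mathfrak g$ from $e^HK$ to the base point. Its component normal to the flat becomes the component of $\Ad(e^{-H})Z$ in $\fn\cap\mathfrak p$. This vanishes exactly when the $\fn$-component of $Z$ lies in $\Lambda_H$. The equivalence follows.

(i) Suppose that $\alpha(H)\in\pi\mathbb Z$ for all $\alpha$. Then $\Ad(e^H)$ maps $\Lambda_0$ to itself with determinant $(-1)^{2\rho(H)/\pi}$. For $0\le s\le1$, the maps $\Lambda_0\to\fn/W$ induced by $\Ad(e^{sH})$ are isomorphisms. So the determinant is positive and $\rho(H)\in\pi\mathbb Z$. Duality of lattices gives (i).

(ii) Every subspace of a symplectic space is spanned by part of a symplectic basis. This gives canonical coordinates $x_k$ with the first property. The functionals which vanish on some $\Lambda_H$ form a smooth image of a manifold of dimension $m+r<2m$, and hence a null set. For each $k$, the map $\varphi\mapsto x_k\circ\varphi$ is a submersion from the symplectic group to $\fn^*$. Thus the coordinates $x_k\circ\varphi$ have the second property for almost every $\varphi$. Take such a $\varphi$ close to the identity and replace $W$ by $\varphi^{-1}W$. By compactness, \eqref{eq:W} is preserved.
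\end{proof}

Put $Y=Ko\subset X$ and $b(go)=|\langle\pi(g)v_\lambda,v_K\rangle|$. For $u=\pi(h)v_\lambda$, the Gaussian beam $f_u$ has modulus $\sqrt D\,b(g^{-1}ho)$ at $gK$. In the next two lemmas we assume
\begin{equation}\label{eq:regular}
t\ge n/\log n .
\end{equation}
Then \eqref{eq:standing} holds with $\eta=\frac12$.

\begin{lemma}\label{lem:beam}
We have $b\circ\iota=b$ and
\[
b(p)\le CD^{-1/4}e^{-c\,\delta(p,Y)^2}+O(n^{-\infty}),\qquad p\in X .
\]
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:J}, because $J$ preserves the line $\mathbb Cv_K$. For the second we use the identity
\begin{equation}\label{eq:square}
\langle\pi(g)v_\lambda,v_K\rangle^2=\langle v_\lambda,v_K\rangle^2\,\langle\pi(\theta(g)^{-1}g)v_\lambda,v_\lambda\rangle .
\end{equation}
Both sides extend holomorphically to $G_{\mathbb C}$ and are left $K_{\mathbb C}$-invariant. Let $N_+$ be the group generated by the positive restricted root spaces. It fixes $v_\lambda$, while $\theta N_+$ is generated by lowering operators. So both sides are right $N_+$-invariant. They agree on $\exp\mathfrak a_{\mathbb C}$, and $K_{\mathbb C}\exp(\mathfrak a_{\mathbb C})N_+$ is open. This proves \eqref{eq:square}. By Lemma~\ref{lem:coherent}(i),
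\begin{equation}\label{eq:btheta}
b(p)\le b(o)\,e^{-\delta(p,\theta p)^2/4}.
\end{equation}

The fixed set of $\theta$ in $X$ is $Y$. Indeed, identify $X$ with the adjoint orbit of a point $H_0$ of the open chamber of $\mathfrak a$. The fixed points are then the points of the orbit which lie in $\mathfrak p$. Each is $K$-conjugate to a dominant element of $\mathfrak a$. That element is also dominant for $G$, so it equals $H_0$.

A fixed tubular neighborhood of $Y$ consists of the points $p=ke^{\Xi z}o$ with $k\in K$, $z\in\fn\cap\mathfrak p$ and $|\Xi z|<c$. Outside it, $\delta(p,\theta p)\ge c\sqrt t$ by compactness and \eqref{eq:metrics}. Inside it, $\theta p=ke^{-\Xi z}o$, and Lemma~\ref{lem:coherent}(ii) gives
\[
\delta(p,\theta p)=\delta(e^{2\Xi z}o,o)\ge c|z|\ge c\,\delta(p,Y).
\]
By \eqref{eq:btheta}, it remains to bound $b(o)$.

If $|z|\le1$, then $b(p)\ge cb(o)$ by \eqref{eq:square} and Lemma~\ref{lem:coherent}(iii). For the invariant probability measure on $X$, these points form a set of measure comparable to $\prod_\alpha(\lambda,\alpha)^{-m_\alpha/2}\asymp D^{-1/2}$. The mean of $b^2$ is $1/D$. Hence $b(o)^2\le CD^{-1/2}$.
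\end{proof}

\begin{lemma}\label{lem:linear}
Let $g,h\in G$.
\begin{enumerate}
\item[(i)] Let $Z,Z'\in\fn$ be small, and suppose that $he^Zo$ and $he^{Z'}o$ lie in $gY$. Then, for some $H$ depending only on $g,h,Z'$,
\[
\dist(Z-Z',\Lambda_H)\le C(|Z|+|Z'|)\,|Z-Z'| .
\]
\item[(ii)] There is a translate $\Lambda$ of some $\Lambda_H$ such that
\[
\dist(z,\Lambda)\le C\bigl(1+\delta(\chi_h(z),gY)\bigr),\qquad|z|\le B^{7/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $KL=K\exp\mathfrak a$, we can write $g^{-1}he^{Z'}=ke^{-H}$. Then $e^{-Z'}e^Zo\in e^HY$. Near $o$, the set $e^HY$ coincides with $\exp(\Lambda_H)o$. Thus $e^{-Z'}e^Zo=e^{Z''}o$ with $Z''\in\Lambda_H$. As a function of $(Z,Z')$, the vector $Z''\in\fn$ is smooth, vanishes for $Z=Z'$, and equals $Z$ for $Z'=0$. Hence $Z''=Z-Z'+O((|Z|+|Z'|)|Z-Z'|)$.

(ii) Let $\mathcal Y=\{w:|w|\le B^4,\ \chi_h(w)\in gY\}$. If $\mathcal Y$ is empty, take $\Lambda=\Lambda_0$. Otherwise fix $w'\in\mathcal Y$, take $H$ from (i) with $Z'=\Xi w'$, and put $\Lambda=w'+\Lambda_H$. Applying $\Xi^{-1}$ to (i), we find that $\mathcal Y$ lies within $C\sqrt n\,B^8/t\le1$ of $\Lambda$.

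If $\delta(\chi_h(z),gY)\le cB^4$, then a nearest point of $gY$ lies in $\chi_h(\mathcal Y)$, and Lemma~\ref{lem:coherent}(iii) gives the estimate. Otherwise it follows from $\dist(z,\Lambda)\le2B^4$.
\end{proof}

\section{A bound for all spherical weights}

In this section $M$ is framed, and we use the subspace $W$ and the coordinates of Lemma~\ref{lem:framed}(ii). By compactness,
\begin{equation}\label{eq:transverse}
|z|\le C\bigl(\dist(z,W)+\dist(z,\Lambda_H)\bigr),\qquad z\in\fn,\ H\in\mathfrak a .
\end{equation}
In the first two lemmas we assume \eqref{eq:regular}. For $\ba\in\mathcal A$, let $f_\ba=f_u$ with $u=\widetilde U_\ba v_\lambda$. Let $\mathcal R\subset\cH_\lambda$ correspond to the range of $P$.

\begin{lemma}\label{lem:kernel}
We have $\sup\mathcal K_{\mathcal R}\le CD(\log n)^{m/2}/B$.
\end{lemma}

\begin{proof}
We have $\mathcal K_{\mathcal R}(gK)=D\|P\pi(g)v_K\|^2$ and $\|\Pi_p\pi(g)v_K\|=b(g^{-1}p)$. By \eqref{eq:remainder}, Lemma~\ref{lem:tiling}(ii) and $b\circ\iota=b$, it suffices to prove that
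\begin{equation}\label{eq:badsum}
\sum_j\int_Sb(g^{-1}\chi_j(z))^2\,dz\le C(\log n)^{m/2}/B .
\end{equation}
By Lemma~\ref{lem:beam}, the indices with $\delta(g_jo,gY)>CB^3$ contribute $O(n^{-\infty})$. The other points $g_jo$ are the centers of disjoint $\delta$-balls of volume comparable to $B^{6m}$. By \eqref{eq:metrics}, these balls lie within $d_X$-distance $CB^3/\sqrt t$ of $gY$, which has codimension $m$. Since $\vol(X)=D$, their number is at most $CDt^{-m/2}B^{-3m}$.

For each such $j$, take $\Lambda$ from Lemma~\ref{lem:linear}(ii) with $h=g_j$. By Lemma~\ref{lem:framed}(ii) and compactness, the gradient of every coordinate function along $\Lambda$ is bounded below. So $S$ meets every translate of $\Lambda$ in a set of $m$-dimensional measure at most $CB^{3(m-1)}B^2$. The $j$th term of \eqref{eq:badsum} is therefore at most
\[
CD^{-1/2}\int_Se^{-c\dist(z,\Lambda)^2}\,dz+O(n^{-\infty})\le CD^{-1/2}B^{3m-1}.
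\]
Thus the sum is at most $CD^{1/2}t^{-m/2}/B$. Now use $D\le Cn^m$ and \eqref{eq:regular}.
\end{proof}

\begin{lemma}\label{lem:classes}
The set $\mathcal A$ can be divided into at most $Cn^{m/2}$ classes so that $\sum|f_\ba|\le CD^{1/4}$ everywhere for the sum over each class.
\end{lemma}

\begin{proof}
For $s>0$, divide $\fn/W$ into a grid of cubes of side $s$. The \emph{$s$-label} of $z\in\fn$ is the cube containing $z+W$. A ball of radius $s'\ge s$ carries at most $C(s'/s)^m$ such labels. We give each $\ba=(j,Q,a)$ three labels.

Put $s=B^2/\sqrt t$, and let $\mathcal N$ be a maximal $s$-separated subset of $(X,d_X)$. Fix a finite cover of $X$ by sets $\{h_ie^Zo:|Z|<c_2\}$, independent of $\lambda$, with $c_2$ small. Write each $q\in\mathcal N$ as $h_qo$, where $h_q=h_ie^{Z_q}$ and $|Z_q|<c_2$. To the kept pair $(j,Q)$, with center $p=\chi_j(z_Q)$, assign a point $q\in\mathcal N$ with $d_X(p,q)\le s$. By \eqref{eq:metrics} and Lemma~\ref{lem:coherent}(ii),
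\[
p=\chi_{h_q}(y),\qquad|y|\le CB^2\sqrt{n/t}\le B^3 .
\]
The first label of $\ba$ consists of $i$ and the $s$-label of $Z_q$. The second is the $B^2$-label of $y$. The third is the $1$-label of $a$. A class consists of the triples with three given labels. The number of classes is at most
\[
Cs^{-m}\cdot(n/t)^{m/2}\cdot B^{2m}=Cn^{m/2}.
\]

Fix a class and a point $gK$. Call a pair $(j,Q)$ occurring in this class \emph{near} if its center satisfies $\delta(p,gY)\le C_1B^2$. If $C_1$ is large, the other pairs contribute $O(n^{-\infty})$ at $gK$, by \eqref{eq:U} and Lemma~\ref{lem:beam}. We claim that the number of near pairs is bounded.

Let $q,q'$ be assigned to near pairs. By \eqref{eq:metrics}, they are within $d_X$-distance $Cs$ of points $h_ie^Zo$ and $h_ie^{Z'}o$ of $gY$. The first labels agree, so $\dist(Z-Z',W)\le Cs$. By \eqref{eq:transverse} and Lemma~\ref{lem:linear}(i),
\[
|Z-Z'|\le Cs+C'c_2|Z-Z'|,
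\]
where $C'$ depends only on $M$ and $W$. We choose $c_2<1/(2C')$. Then $d_X(q,q')\le Cs$, so only boundedly many points $q$ occur.

Now fix $q$. By Lemma~\ref{lem:linear}(ii) with $h=h_q$, the points $y$ of the near pairs assigned to $q$ lie within $CB^2$ of one translate of some $\Lambda_H$. They have the same $B^2$-label. By \eqref{eq:transverse} they lie in a ball of radius $CB^2$, and by Lemma~\ref{lem:tiling}(i) they are $cB^2$-separated. This proves the claim.

Finally, fix a near pair $(j,Q)$ and take $\Lambda$ from Lemma~\ref{lem:linear}(ii) with $h=g_j$. By \eqref{eq:U} and Lemma~\ref{lem:beam}, up to an error $O(n^{-\infty})$,
\begin{align*}
|f_\ba(gK)|&\le CD^{1/4}\int\kappa_a(z)e^{-c\dist(z,\Lambda)^2}\,dz\\
&\le CD^{1/4}\sum_\sigma\bigl(1+\dist(z_Q+\sigma a,\Lambda)\bigr)^{-5m}.
\end{align*}
Fix $\sigma$. Since $W$ is spanned by coordinate axes, $\sigma W=W$. So $\dist(\sigma a-\sigma a',W)\le C$ whenever $a$ and $a'$ have the same $1$-label. By \eqref{eq:transverse}, at most $Ck^{2m}$ indices $a$ of the class satisfy $\dist(z_Q+\sigma a,\Lambda)\le k$, for each $k\ge1$. The sum over $a$ is therefore at most $CD^{1/4}$.
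\end{proof}

\begin{proposition}\label{prop:energy}
For every $\lambda\in\Gamma^+$,
\[
\cE(\cH_\lambda)\le C(1+|\lambda|)^m .
\]
In particular, the spaces $\cH_\lambda$ with $\lambda$ in a closed subcone of the open Weyl chamber have orthonormal bases with a common bound.
\end{proposition}

\begin{proof}
We may assume that $n$ is large. If \eqref{eq:regular} holds, then Proposition~\ref{prop:global} and Lemmas~\ref{lem:complete}, \ref{lem:kernel} and~\ref{lem:classes} give
\[
\cE(\cH_\lambda)\le Cn^{m/2}D^{1/2}+CD(\log n)^{m/2+1}/B\le Cn^m .
\]
Otherwise some simple restricted root satisfies $(\lambda,\alpha)\le Cn/\log n$. Then $D\le Cn^m/\log n$ by \eqref{eq:dimension}. Since $\mathcal K_{\cH_\lambda}=D$, Lemma~\ref{lem:complete} with $\mathcal S=\varnothing$ gives the same bound. The last assertion follows from \eqref{eq:dimension} and Lemma~\ref{lem:haar}.
\end{proof}

\section{Proofs of Theorem~\ref{thm:sym} and Corollary~\ref{cor:list}}

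We show that in rank at least three, a fixed proportion of the weights in each eigenspace stay away from the walls. We use the following known results. Part (i) comes from the circle method; see \cite[Theorem~4]{HB} and \cite[Chapter~11]{Iw2}. In part (ii), the upper bound is due to Iwaniec~\cite{Iw1} and to Duke and Schulze-Pillot~\cite{DS}, and the lower bound is Siegel's.

\begin{lemma}\label{lem:arithmetic}
Let $\Gamma_0\subset\mathbb R^r$ be a lattice on which the inner product is integral, let $h$ be a spherical harmonic of positive degree, and let $\epsilon>0$. Consider the sum of $h(\xi/|\xi|)$ over the points $\xi\in\Gamma_0$ with $|\xi|^2=N$.
\begin{enumerate}
\item[(i)] If $r\ge4$, the sum is $O(N^{(r-1)/4+\epsilon})$. The number of terms is
\[
\frac{c_rN^{r/2-1}}{\operatorname{covol}\Gamma_0}\prod_p\mathfrak s_p(N)+O(N^{(r-1)/4+\epsilon}),
\]
where $c_r>0$ and $\mathfrak s_p(N)$ is the $p$-adic density of solutions. The product over the primes not dividing twice the discriminant is at least $cN^{-\epsilon}$.
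\item[(ii)] If $2\mathbb Z^3\subset\Gamma_0\subset\mathbb Z^3$ and $4\nmid N$, the sum is $O(N^{1/2-\epsilon_0})$ for an absolute $\epsilon_0>0$. For $\Gamma_0=\mathbb Z^3$ and $4\nmid N$, the number of terms is zero or at least $cN^{1/2-\epsilon}$.
\end{enumerate}
\end{lemma}

Set
\[
S_N=\{\xi\in\rho+\Gamma:|\xi|^2=N\},\qquad S_N^+=S_N\cap(\rho+\Gamma^+).
\]

\begin{lemma}\label{lem:shell}
Let $M$ be framed and $r\ge3$. There is $c>0$ such that, for every $N$, at least $c\,\#S_N^+$ points $\xi\in S_N^+$ satisfy $(\xi,\alpha)\ge c|\xi|$ for all $\alpha\in\Sigma^+$.
\end{lemma}

\begin{proof}
Let $\widehat S_N=N^{-1/2}S_N$. We first show that every infinite sequence of distinct nonempty sets $\widehat S_N$ equidistributes on the unit sphere. By Lemma~\ref{lem:framed}(i), $\Gamma$ has index at most two in $\Gamma'=\Gamma+\mathbb Z\rho$. So $\rho+\Gamma$ is either $\Gamma'$ or $\Gamma'\setminus\Gamma$.

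\smallskip
\noindent\textit{Case 1: $r\ge4$.} The root system is irreducible, so we may scale the inner product to be integral on $\Gamma'$. Let $k$ be the largest integer with $S_N\subset k\Gamma'$. If $\Gamma'\ne\Gamma$, then $k$ is odd. In either case $S_N=kS_{N/k^2}$, so we may assume that $k=1$. Along our sequence we then have $N\to\infty$.

Apply Lemma~\ref{lem:arithmetic}(i) to $\Gamma'$, and subtract the result for $\Gamma$ if $\Gamma\ne\Gamma'$. In the main term, the subtraction only replaces $\mathfrak s_2$ by the density of solutions in the coset. For each prime $p$, the set $S_N$ contains a point outside $p\Gamma'$. By Hensel's lemma, the density at $p$ is bounded below independently of $N$. We use this for the finitely many primes dividing twice the discriminant, and obtain $\#S_N\ge cN^{r/2-1-\epsilon}$. Since $r/2-1>(r-1)/4$, Weyl's criterion applies.

\smallskip
\noindent\textit{Case 2: $r=3$.} In suitable orthonormal coordinates the roots are the $\pm e_i\pm e_j$, possibly together with the $\pm e_i$ or the $\pm2e_i$ or both. By the definition of $\Gamma$ and Lemma~\ref{lem:framed}(i),
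\[
2\mathbb Z^3\subset\Gamma\subset\Gamma'\subset\mathbb Z^3 .
\]
Suppose that $4\nmid N$. The parities of the coordinates of a solution of $|\xi|^2=N$ are determined by $N$ up to order. Thus $S_N$ contains at least a third of the solutions in $\mathbb Z^3$.

If $4\mid N$, all solutions in $\mathbb Z^3$ are even, so $S_N$ contains all of them. Then $\widehat S_N$ is the set of directions of all solutions in $\mathbb Z^3$ for the number $N/4^k$ which is not divisible by $4$. In both situations Lemma~\ref{lem:arithmetic}(ii) and Weyl's criterion apply.

\smallskip
Now fix a closed spherical cap of positive measure inside the open chamber. All but finitely many of the sets $\widehat S_N$ have a fixed positive proportion of their points in this cap. For large $N$, these points come from $S_N^+$, and the assertion follows. For the exceptional sets $\widehat S_N$, and for bounded $N$, the points of $S_N^+$ have only finitely many directions in total. These directions lie in the open chamber, because $\rho+\Gamma^+$ does. So all such points satisfy the inequality once $c$ is small.
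\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
The complex eigenspaces are the spaces
\[
\cH=\bigoplus_{\lambda+\rho\in S_N^+}\cH_\lambda,
\]
and $\cH=\overline\cH$. For each pair $\cH_\lambda\ne\overline{\cH_\lambda}$, use $\sqrt2$ times the real and imaginary parts of a minimizing basis of one of the two spaces. By Proposition~\ref{prop:energy},
\[
\cE(\cH)\le2\sum_{\lambda+\rho\in S_N^+}\cE(\cH_\lambda)\le CN^{m/2}\,\#S_N^+ .
\]
By Lemma~\ref{lem:shell} and \eqref{eq:dimension}, $\dim\cH\ge cN^{m/2}\,\#S_N^+$. Hence $\cE(\cH)\le C\dim\cH$, and Lemma~\ref{lem:haar} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:list}]
All the listed spaces are simply connected and irreducible, of rank at least three. We verify \eqref{eq:W}. List the positive restricted roots with multiplicity. It suffices to divide this list into blocks of the forms
\[
\{\alpha,\alpha\},\qquad\{\alpha,\alpha,2\alpha\},\qquad
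\{\alpha,\alpha,\gamma,\gamma'\}\ \text{with}\ \gamma\pm\gamma'=\pm2\alpha .
\]
To see this, we construct $W$ as a direct sum over the blocks. Let $z_1,z_2,\dots$ be the complex coordinates of a block. Changing the sign of a root amounts to conjugating its coordinate, so in the third form we may assume that $\gamma-\gamma'=2\alpha$. Replace $z_1,z_2$ by the real linear coordinates
\[
u=z_1+iz_2,\qquad v=\bar z_1+i\bar z_2 .
\]
On $\Lambda_H$ we have $u=e^{2i\alpha(H)}v$. For the three forms take
\[
\{v=0\},\qquad\{z_3=u,\ \operatorname{Re}v=0\},\qquad\{z_3=u,\ z_4=iv\},
\]
which have real dimensions $2$, $3$ and $4$. Consider a point of one of these subspaces which lies in $\Lambda_H$. In the second case, $v=e^{-2i\alpha(H)}z_3$ is real, so $v=0$. In the third, $z_4=ie^{-2i\alpha(H)}z_3$ lies in both $ie^{i\gamma'(H)}\mathbb R$ and $e^{i\gamma'(H)}\mathbb R$, so again $v=0$. In all three cases $u=v=0$, and the point is zero.

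It remains to remove blocks of the last two forms until all multiplicities are even. The multiplicities are tabulated in \cite[Chapter~X]{He1}. For $SU(2p)/Sp(p)$ they all equal $4$.

For the complex and quaternionic Grassmannians, the roots $e_i\pm e_j$, $e_i$, $2e_i$ have multiplicities $2,\,2(q-p),\,1$ and $4,\,4(q-p),\,3$, respectively. For $SO(2p)/U(p)$ they are $4,4,1$ if $p$ is odd and $4,0,1$ if $p$ is even. If the roots $e_i$ occur, remove $\{e_i,e_i,2e_i\}$ for each $i$. If they do not, the rank is even by assumption, and we remove $\{e_i-e_{i+1},e_i-e_{i+1},2e_i,2e_{i+1}\}$ for each odd $i$.

For the real Grassmannians, $e_i\pm e_j$ has multiplicity $1$ and $e_i$ has even multiplicity $q-p\ge2\lfloor p/2\rfloor$. Orient the complete graph on $\{1,\dots,p\}$ so that at most $\lfloor p/2\rfloor$ edges leave each vertex. For each edge $i\to j$, remove $\{e_i,e_i,e_i+e_j,e_i-e_j\}$.

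The three exceptional spaces have root system $F_4$. The long roots $e_i\pm e_j$ have multiplicity $1$, and the short roots have multiplicity $2$, $4$ or $8$. Remove $\{e_i,e_i,e_i+e_j,e_i-e_j\}$ for each edge $i\to j$ of the cycle $1\to3\to2\to4\to1$. The remaining long roots form the pairs $e_1+e_2,\ e_3+e_4$ and $e_1-e_2,\ e_3-e_4$. Remove each pair together with two copies of its half-sum, which is a short root.

Thus every listed space is framed, and Theorem~\ref{thm:sym} applies.
\end{proof}

\end{document}
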